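\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Gc}{\mathcal{G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Global Well-Posedness of the 3D Primitive Equations with Transport Noise and No Thermal Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
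\maketitle

\begin{abstract}
We consider the viscous 3D primitive equations with no diffusion in the temperature equation. The temperature is advected by the fluid and, in the Stratonovich sense, by a linear vertical shear driven by two Brownian motions. The noise is smooth in space and conserves every $L^p$ norm of the temperature. We prove that for every non-zero noise intensity, and for initial data of any size, the classical solution is unique and almost surely global. The velocity is controlled by the decomposition into barotropic and baroclinic modes. This leaves out the horizontal gradient of the vertical velocity, which is as singular as the temperature gradient. We show that the random shear averages it along particle trajectories up to a logarithmic loss, and we conclude by an iterated stopping time argument.
\end{abstract}

{\small\textbf{\textit{MSC2020---}} 35Q86, 60H15, 60H50, 76M35, 86A05}

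\tableofcontents

\section{Introduction}

The primitive equations describe large-scale flows of the ocean and the atmosphere in hydrostatic balance. The stirring of temperature by unresolved motion is usually represented in them by an eddy diffusivity. Here we remove that diffusivity and keep a random advection in its place. The system is
\begin{gather}
\label{eq:v}
\partial_t v+(v\cdot\nabla)v+w\partial_z v+\nabla p+fv^\perp-\mu\Delta v-\nu\partial_{zz}v=F,\\
\label{eq:p}
\partial_z p=T,\qquad \div v+\partial_z w=0,\\
\label{eq:T}
dT+(v\cdot\nabla T+w\partial_z T)\,dt+\gamma z\,\nabla T\circ dW=0.
\end{gather}
The unknowns are the horizontal velocity $v$, the vertical velocity $w$, the pressure $p$ and the temperature $T$. The operators $\nabla$, $\div$ and $\Delta$ are horizontal. The viscosities $\mu,\nu$ are positive, $f\in\Rb$ is the Coriolis parameter, $F$ is a given force, $W$ is a Brownian motion in $\Rb^2$ and $\gamma\in\Rb$ is the intensity of the noise.

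The mathematical theory goes back to Lions, Temam and Wang \cite{LTW}. With full viscosity and full diffusivity, strong solutions are global by the work of Cao and Titi \cite{CT07}, Kobelkov \cite{Kob} and Kukavica and Ziane \cite{KZ}. The diffusivity may be only vertical \cite{CT12,CLT20} or only horizontal \cite{CLT14,CLT16}, see the survey \cite{LT} and the recent paper \cite{WZ}. All these theorems require diffusion of $T$ in at least one direction. Without any, we know of no global regularity theorem for large data, even in two dimensions. Luo and Wang \cite{LW} recently obtained one for small perturbations in the non-rotating 2D case. The situation is thus very different from that of the viscous, non-diffusive 2D Boussinesq system, which is globally regular \cite{Chae,HL}. The reason is that in the hydrostatic model $w$ has no more horizontal regularity than $T$.

The stochastic theory also relies on diffusion. Global solutions with multiplicative noise were constructed in \cite{DGTZ}. Brze\'zniak and Slav\'ik \cite{BS} admitted noise that depends on the gradient of the solution and is small compared with the dissipation. Agresti, Hieber, Hussein and Saal \cite{AHHS} treated transport noise under a parabolicity condition, and Saal and Slav\'ik \cite{SS} treated horizontal viscosity and diffusivity. Equation \eqref{eq:T} is not parabolic. Its It\^o corrector is cancelled exactly in the energy balance, and $T(t)$ is a rearrangement of $T(0)$.

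Our main result, Theorem \ref{thm:global}, states that for every $\gamma\neq0$ the classical solutions of \eqref{eq:v}--\eqref{eq:T} in a horizontally periodic layer are almost surely global. There is no condition on the size of the data or of $\gamma$.

To our knowledge, this is the first large-data global regularity theorem for the primitive equations with an active temperature and no thermal diffusion. It is also a result on regularization by noise. Flandoli, Gubinelli and Priola \cite{FGP} showed that transport noise regularizes linear transport equations. For the 3D Navier--Stokes equations, Flandoli and Luo \cite{FL} and Agresti \cite{Ag} obtain global solutions with high probability, for a noise that is strong and is chosen according to the size of the data. In Theorem \ref{thm:global} a single, arbitrarily weak noise works for all data with probability one. We stress that the noise acts only in the temperature equation, and that nothing is claimed for $\gamma=0$.

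The plan of the proof is taken from \cite{BS}. That paper combines the barotropic--baroclinic decomposition of \cite{CT07} with a chain of estimates and stopping times which ends in a blow-up criterion. With $T$ merely bounded, such a chain still controls the velocity gradient by $L=\log\|\nabla_3T\|_\infty$, with the exception of $\nabla w$. The missing term behaves like a vertical average of $\nabla T$. In the frame moving with the noise, the vertical line has the random slope $\gamma W_t$. The part of the average coming from a given dyadic range of distances is therefore the gradient of a bounded function, evaluated at $W_t$. An inequality of Davie \cite{Davie} bounds the time integral of such a gradient.

Two difficulties remain. First, the bounded function is itself moved by the flow that we are trying to estimate. We deal with this by a bootstrap on the time scale. Second, there is almost no room for logarithmic losses. We therefore freeze the flow on partitions whose meshes decrease doubly exponentially. The resulting growth rate of $L$ is $L\log L$, which is just slow enough to exclude blow-up.

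Several other known ideas enter. That a Brownian shear improves averages of solutions is the principle of the stochastic averaging lemmas of Lions, Perthame and Souganidis \cite{LPS}. The correctors in Section \ref{sec:traj} are instances of the It\^o--Tanaka trick used in \cite{FGP}. The comparison of successive partitions in Section \ref{sec:avg} follows the proof of L\^e's stochastic sewing lemma \cite{Le}. The continuation argument is of Beale--Kato--Majda type \cite{BKM}.

Section 2 contains the setting and the statements. Maximal solutions are constructed in Section 3, and Section 4 shows that they are global. An estimate for linear stochastic equations is proved in the Appendix.

\section{Mathematical setting}

\subsection{Reformulation of the problem}

Let $\Mc=\Tb^2\times(0,1)$, with points $(x,z)$. Functions on $\Mc$ are identified with periodic functions on $\Rb^2\times(0,1)$. We write $\nabla_3=(\nabla,\partial_z)$, $u=(v,w)$ and $\omega=\partial_zv$. The boundary and initial conditions are
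\[
\partial_zv=0,\quad w=0\quad\text{at }z=0,1,\qquad (v,T)(0)=(v_0,T_0).
\]
Let $\Ac g=\int_0^1g\,dz$ and $\Rc g=g-\Ac g$ be the barotropic and baroclinic modes of $g$. Then
\[
w=-\int_0^z\div v\,dz',\qquad \div\Ac v=0.
\]
Let $P_2$ be the Helmholtz--Leray projection on $\Tb^2$ and put
\begin{gather*}
P=\Rc+P_2\Ac,\qquad \Lc=\mu\Delta+\nu\partial_{zz},\\
\Pi=\int_0^zT\,dz',\qquad \Nc=(v\cdot\nabla)v+w\omega+fv^\perp-F.
\end{gather*}
Since $p-\Pi$ does not depend on $z$, equations \eqref{eq:v} and \eqref{eq:p} become
\begin{equation}\label{eq:v2}
\partial_tv-\Lc v=-\nabla\Rc\Pi-P\Nc.
\end{equation}
Applying $-\int_0^z\div$ to \eqref{eq:v2} leaves only baroclinic terms:
\begin{equation}\label{eq:w}
\partial_tw-\mu\Delta w=-\Delta\rho+\div\Gc,\qquad \Gc=-\nu\omega+\int_0^z\Rc\Nc\,dz'.
\end{equation}
Here $\rho=-\int_0^z\Rc\Pi\,dz'$ vanishes at $z=0,1$ and solves $-\partial_{zz}\rho=T$, so that
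\[
\rho(x,z)=\int_0^1K(z,z')T(x,z')\,dz',\qquad K(z,z')=\min(z,z')\,(1-\max(z,z')).
\]

Let $\Sigma_t(x,z)=(x+\gamma zW_t,z)$ and $\theta(t)=T(t)\circ\Sigma_t$. It\^o's formula for the horizontal Fourier coefficients shows that \eqref{eq:T} is equivalent to
\begin{equation}\label{eq:theta}
\partial_t\theta+\tilde u\cdot\nabla_3\theta=0,\qquad \tilde u=(v-\gamma wW_t,\,w)\circ\Sigma_t.
\end{equation}
The field $\tilde u$ is divergence free and tangent to the boundary. Let $\tilde\Phi_{s,t}$ be its flow. Then $\Phi_{s,t}=\Sigma_t\circ\tilde\Phi_{s,t}\circ\Sigma_s^{-1}$ is the flow of
\begin{equation}\label{eq:flow}
dX=v(t,X,Z)\,dt+\gamma Z\,dW,\qquad dZ=w(t,X,Z)\,dt.
\end{equation}
It consists of volume preserving $C^1$ diffeomorphisms of $\Rb^2\times[0,1]$, and $T(t)\circ\Phi_{s,t}=T(s)$.

\subsection{Function spaces and operators}

Fix $\alpha\in(0,1)$. The norms of $L^q(\Mc)$ and $C^{k,\alpha}(\overline\Mc)$ are written $\|\cdot\|_q$ and $\|\cdot\|_{k,\alpha}$. Let
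\[
V=\{v\in C^{2,\alpha}(\overline\Mc;\Rb^2):\ \div\Ac v=0,\ \partial_zv=0\text{ at }z=0,1\}.
\]
The projection $P$ is bounded on $C^{0,\alpha}$ and on $L^q$ for $1<q<\infty$.

Even reflection in $z$ turns \eqref{eq:v2} into a heat equation on a three-dimensional torus. We use the following classical facts about $\partial_tg-\Lc g=G$ on that torus, see \cite{BCD,LSU}. Let $G=G_0+\div_3G_1$. On a bounded interval $[0,t]$,
\begin{align}
\label{eq:S1}
\sup\|g\|_{2,\alpha}&\le C\big(\|g(0)\|_{2,\alpha}+\sup\|G\|_{0,\alpha}\big),\\
\label{eq:S2}
\sup\|g\|_{1,\alpha}&\le C\big(\|g(0)\|_{1,\alpha}+\sqrt t\,\sup\|G_0\|_{0,\alpha}+\sup\|G_1\|_{0,\alpha}\big).
\end{align}
If $g(0)=0$, $5<q<\infty$ and $\vartheta=1-5/q$, then
\begin{equation}\label{eq:S3}
\|\nabla_3g\|_{L^q_{t,x,z}}+\|g\|_{C^{\vartheta/2,\vartheta}}\le C\big(\|G_0\|_{L^q_{t,x,z}}+\|G_1\|_{L^q_{t,x,z}}\big),
\end{equation}
where $C^{\vartheta/2,\vartheta}$ is the parabolic H\"older space.

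Let $Q_{-1}$ be the horizontal mean, and let $Q_j$, $j\ge0$, be the Littlewood--Paley blocks in $x$ at frequency $2^j$. We use Bernstein's inequalities and
\begin{equation}\label{eq:LP}
\|e^{t\Delta}Q_jg\|_\infty\le Ce^{-c4^jt}\|Q_jg\|_\infty,\qquad j\ge0.
\end{equation}
We also use that multiplication by a function in $C^{1/2}(\Tb^2)$ is bounded for the norm $\sup_j2^{bj}\|Q_jg\|_{L^\infty(\Tb^2)}$ when $0\le b<1/2$, see \cite[Chapter 2]{BCD}.

\subsection{Stochastic preliminaries}

Let $W$ be a Brownian motion in $\Rb^2$ on a stochastic basis $(\Omega,\Fc,(\Fc_t),\Pb)$ satisfying the usual conditions. For a time or a stopping time $s$ we write
\[
\|Y\|_{p|s}=\big(\Eb[\,|Y|^p\mid\Fc_s]\big)^{1/p}.
\]
Davie \cite[Proposition 2.1]{Davie} proved that every bounded Borel function $\phi$ satisfies
\[
\Eb\Big|\int_0^1\big(\phi(t,W_t+x)-\phi(t,W_t)\big)\,dt\Big|^2\le C|x|^2\sup|\phi|^2,\qquad x\in\Rb^2.
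\]
If $\nabla\phi$ is continuous, we may let $x\to0$ and rescale to get
\begin{equation}\label{eq:Davie}
\Eb\Big|\int_0^\delta\nabla\phi(t,W_t)\,dt\Big|^2\le C\delta\sup|\phi|^2.
\end{equation}
We also need a form of the John--Nirenberg inequality, cf.\ \cite{Le2}.

\begin{lemma}\label{lem:JN}
Let $G$ be a continuous adapted process on $[s,\infty)$ such that $\|G_{t'}-G_t\|_{2|t}\le A$ whenever $s\le t\le t'\le t+\delta$. Then for every finite stopping time $\sigma\ge s$ and every $p<\infty$,
\[
\Big\|\sup_{t\in[\sigma,\sigma+\delta]}|G_t-G_\sigma|\Big\|_{p|\sigma}\le C_pA.
\]
\end{lemma}

\begin{proof}
By discretization and Fatou's lemma, the hypothesis remains true when $t$ is a stopping time and $t'$ is $\Fc_t$-measurable. Comparing with $G_{\sigma+\delta}$, we get $\|G_{\sigma'}-G_\sigma\|_{2|\sigma}\le2A$ for all stopping times $\sigma'\in[\sigma,\sigma+\delta]$. So the conditional probability that $G$ moves by $4A$ within time $\delta$ after a stopping time is at most $1/4$. By iteration, the supremum exceeds $4kA$ with conditional probability at most $4^{-k}$.
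\end{proof}

\subsection{Definition of solutions}

Throughout, $v_0\in V$, $T_0\in C^{1,\alpha}(\overline\Mc)$ and $F$ are deterministic. The force $F$ is continuous on $[0,\infty)\times\overline\Mc$ and locally bounded in time with values in $C^{0,\alpha}$.

\begin{definition}
A \emph{local solution} is a triple $(v,T,\xi)$ with the following properties.
\begin{enumerate}
\item $\xi>0$ is a stopping time, and $(v,T)$ is adapted and continuous on $[0,\xi)\times\overline\Mc$.
\item Almost surely, $(v,T)$ is bounded in $V\times C^{1,\alpha}$ on compact subintervals of $[0,\xi)$.
\item Almost surely, $(v,T)(0)=(v_0,T_0)$, and \eqref{eq:v2} and \eqref{eq:theta} hold on $[0,\xi)$.
\end{enumerate}
It is \emph{maximal} if every local solution is a restriction of it, and \emph{global} if $\xi=\infty$ almost surely.
\end{definition}

By interpolation, a solution is continuous in time with values in $C^2\times C^1$.

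\subsection{Main results}

\begin{theorem}\label{thm:max}
For every $\gamma\in\Rb$ there is a unique maximal solution $(v,T,\xi)$. Almost surely on $\{\xi<\infty\}$,
\begin{equation}\label{eq:blowup}
\sup_{t<\xi}\big(\|v(t)\|_{2,\alpha}+\|T(t)\|_{1,\alpha}\big)=\infty.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:global}
Let $\gamma\ne0$. Then the maximal solution is global. Moreover, for every $t_*>0$ there are $C,\vartheta>0$, depending on $t_*$, the coefficients and the data, such that
\begin{equation}\label{eq:tail}
\Pb\Big(\sup_{t\le t_*}\|\nabla_3T(t)\|_\infty>R\Big)\le C\exp\big(-(\log R)^\vartheta\big),\qquad R\ge2.
\end{equation}
\end{theorem}

\section{Existence of maximal solutions}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Fix a continuous path $W$. Composition with $\Sigma_t^{\pm1}$ is bounded on $C^{k,\alpha}$, locally uniformly in $t$. Solutions of \eqref{eq:theta} satisfy the usual transport estimate
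\begin{equation}\label{eq:transport}
\|\theta(t)\|_{1,\alpha}\le\|T_0\|_{1,\alpha}+C\int_0^t\big(\|\nabla_3\tilde u\|_\infty\|\theta\|_{1,\alpha}+\|\tilde u\|_{1,\alpha}\|\nabla_3\theta\|_\infty\big)\,ds.
\end{equation}
Let $\mathcal X$ be the set of continuous $v$ on $[0,t_0]\times\overline\Mc$ with $v(t)\in V$, $\|v(t)\|_{1,\alpha}\le R_1$ and $\|v(t)\|_{2,\alpha}\le R_2$ for all $t$. It is complete for the norm $\sup_t\|\cdot\|_{1,\alpha}$. Given $v\in\mathcal X$, solve \eqref{eq:theta} to obtain $T$. Let $v'$ solve the heat equation with datum $v_0$ and with the right-hand side of \eqref{eq:v2} computed from $(v,T)$.

We have $\|u\|_{1,\alpha}\le CR_2$ and $\|\Nc\|_{0,\alpha}\le C(1+R_1^2)$. If $t_0$ is small in terms of $R_2$, then \eqref{eq:transport} gives $\|T\|_{1,\alpha}\le C\|T_0\|_{1,\alpha}$. Choose
\[
R_1=C\|v_0\|_{1,\alpha}+1,\qquad R_2=C\big(\|v_0\|_{2,\alpha}+\|T_0\|_{1,\alpha}+1+R_1^2\big)
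\]
with $C$ large. By \eqref{eq:S1}, and by \eqref{eq:S2} with $G_1=0$, we get $v'\in\mathcal X$ for small $t_0$.

For two elements of $\mathcal X$, the difference $\theta_1-\theta_2$ is transported by $\tilde u_1$ with source $(\tilde u_2-\tilde u_1)\cdot\nabla_3\theta_2$. Hence $\sup\|T_1-T_2\|_{0,\alpha}\le Ct_0\sup\|v_1-v_2\|_{1,\alpha}$. We apply \eqref{eq:S2} with the temperature term in divergence form and find
\[
\sup\|v_1'-v_2'\|_{1,\alpha}\le C(\sqrt{t_0}+t_0)\sup\|v_1-v_2\|_{1,\alpha}.
\]
Thus $v\mapsto v'$ is a contraction for small $t_0$. The same inequality gives uniqueness.

On a bounded time interval, $t_0$ is bounded below in terms of $\sup|W|$ and the norms of the data. Restarting the construction therefore gives a maximal solution satisfying \eqref{eq:blowup}. The iterates up to time $t$ are measurable functions of $W|_{[0,t]}$, so the solution is adapted and $\xi$ is a stopping time.
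\end{proof}

\section{Existence of global solutions}

Let $\gamma\neq0$ and fix $t_*\ge1$. The symbol $\lesssim$ hides deterministic constants. They may depend on $t_*$, $\alpha$, the coefficients, the data and the integrability exponents. They never depend on the parameters $N$, $\lambda$, $\ell$, $j$ introduced below, or on the choice of a trajectory.

\subsection{$L^q$ estimates}

The first proposition uses nothing about the temperature except $\|T(t)\|_\infty=\|T_0\|_\infty$.

\begin{proposition}\label{prop:Lq}
On $[0,t_*\wedge\xi)$ we have, for every $q<\infty$,
\begin{equation}\label{eq:Lq}
\|\Nc\|_{L^q_{t,x,z}}+\|v\|_{C^{1/4,1/2}}+\|\omega\|_{C^{1/4,1/2}}\lesssim1.
\end{equation}
\end{proposition}

\begin{proof}
Testing \eqref{eq:v2} with $v$ gives $\sup\|v\|_2^2+\int\|\nabla_3v\|_2^2\,dt\lesssim1$. Let $q\ge6$.

\emph{Step 1: the velocity.} We use the two-dimensional character of the pressure in the form given in \cite{GKVZ}. Since $\Ac(u\cdot\nabla_3v)=\div\Ac(v\otimes v)$, equation \eqref{eq:v2} reads
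\[
\partial_tv+u\cdot\nabla_3v-\Lc v=-\nabla\Rc\Pi-P(fv^\perp-F)+\pi,\qquad \pi=(I-P_2)\div\Ac(v\otimes v).
\]
Test with $|v|^{q-2}v$ and let $D=\int_\Mc|v|^{q-2}|\nabla_3v|^2$. After an integration by parts in the first term, the first two terms on the right contribute at most $\varepsilon D+C_\varepsilon(1+\|v\|_q^q)$.

The field $\pi$ is independent of $z$. With $1/r=1/2+1/q$ it satisfies $\|\pi\|_{L^r(\Tb^2)}\lesssim\|v\|_q\|\nabla v\|_2$. The embedding $W^{1,q'}(\Tb^2)\subset L^{r'}(\Tb^2)$ gives
\[
\big\|\Ac|v|^{q-1}\big\|_{L^{r'}(\Tb^2)}\lesssim D^{1/2}\|v\|_q^{q/2-1}+\|v\|_q^{q-1}.
\]
Hence $\frac d{dt}\|v\|_q^q\lesssim(1+\|\nabla v\|_2^2)(1+\|v\|_q^q)$, and $\sup\|v\|_q\lesssim1$.

\emph{Step 2: the vertical shear.} The function $\omega$ vanishes at $z=0,1$ and is a weak solution of
\[
\partial_t\omega+u\cdot\nabla_3\omega-\Lc\omega=-(\omega\cdot\nabla)v+(\div v)\omega-f\omega^\perp-\nabla T+\partial_zF.
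\]
Test with $|\omega|^{q-2}\omega$ and move the derivatives off $v$, $T$ and $F$ on the right-hand side. Let now $D=\int_\Mc|\omega|^{q-2}|\nabla_3\omega|^2$. The right-hand side is bounded by a multiple of
\[
D^{1/2}\|v\|_6\big\||\omega|^{q/2}\big\|_3+D^{1/2}\|\omega\|_q^{q/2-1}\lesssim D^{3/4}\|\omega\|_q^{q/4}+D^{1/2}\|\omega\|_q^{q/2-1}.
\]
The inequalities of Young and Gronwall give $\sup\|\omega\|_q\lesssim1$.

\emph{Step 3: the gradient.} By the previous steps, $\|\Nc\|_{q/2}\lesssim1+\|\nabla v\|_q$. Let $v_1$ solve \eqref{eq:v2} without the term $P\Nc$, with datum $v_0$. By \eqref{eq:S3}, $\nabla v_1$ is bounded in $L^q_{t,x,z}$. The $L^{q/2}$--$L^q$ estimate for the heat semigroup gives
\[
\|\nabla v(t)\|_q\le\|\nabla v_1(t)\|_q+C\int_0^t(t-s)^{-\frac12-\frac3{2q}}\big(1+\|\nabla v(s)\|_q\big)\,ds.
\]
The kernel is integrable. Taking the $L^q$ norm in time with a rapidly decreasing exponential weight, we absorb the last term. So $\nabla v$ is bounded in $L^q_{t,x,z}$. As $q$ is arbitrary, so is $\Nc$.

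Finally, we apply \eqref{eq:S3} with $q=10$ to \eqref{eq:v2} and to its vertical derivative $\partial_t\omega-\Lc\omega=-\nabla T-\partial_z\Nc$.
\end{proof}

For $N>e^e+\|\nabla_3T_0\|_\infty$ define
\begin{gather*}
\tau=\tau_N=t_*\wedge\inf\{t<\xi:\|\nabla_3T(t)\|_\infty\ge N\},\\
L=\log N,\qquad\beta=\alpha/2,\qquad c_j=\min(1,N2^{-\beta j}).
\end{gather*}
Note that $\sum_jc_j\lesssim L$.

\begin{proposition}\label{prop:log}
Almost surely $\tau<\xi$. On $[0,\tau]$ we have
\begin{gather}
\label{eq:blocks}
\|Q_jg\|_\infty\lesssim c_j\qquad\text{for }g\in\{T,\rho,\nabla v,w,\partial_zw,\Gc\},\\
\label{eq:L}
\|\nabla v\|_\infty+\|w\|_\infty\lesssim L,\qquad\|\nabla_3v\|_{C^{\beta/2}(\overline\Mc)}\lesssim N.
\end{gather}
\end{proposition}

\begin{proof}
We work first on $[0,\tau\wedge\xi)$. Clearly $\|Q_jT\|_\infty\lesssim\min(1,N2^{-j})\lesssim c_j$, and the same holds for $\rho$. By Duhamel's formula, \eqref{eq:LP} and \eqref{eq:Lq}, for $j\ge0$,
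\begin{align*}
\|Q_j\nabla v(t)\|_\infty&\lesssim2^{-j}+\int_0^te^{-c4^j(t-s)}\Big(4^jc_j+2^j(t-s)^{-3/20}\|\Nc(s)\|_{10}\Big)ds\\
&\lesssim c_j+2^{-j/2}\lesssim c_j.
\end{align*}
This gives \eqref{eq:blocks} for $\nabla v$, $w$ and $\partial_zw$. The functions $v$ and $\omega$ are bounded in $C^{1/2}$. The multiplication property with $b=0$ and with $b=\beta$ therefore gives $\|Q_j\Nc\|_\infty\lesssim c_j$, and \eqref{eq:blocks} follows for $\Gc$. Summing over $j$ proves the first part of \eqref{eq:L}. For the second, interpolate between $\|Q_j\nabla v\|_\infty\lesssim N2^{-\beta j}$ and $\|\nabla_3Q_j\nabla v\|_\infty\lesssim2^j$, and use \eqref{eq:Lq} for $\omega$.

It remains to prove $\tau<\xi$. In this paragraph constants may depend on $N$ and on the path of $W$. The right-hand side of \eqref{eq:v2} is bounded in every $L^q_{t,x,z}$. So \eqref{eq:S3}, applied to $\nabla_3v$, bounds $v$ in $C^{1,\alpha}$, and hence $\Nc$ in $C^{0,\alpha}$. Let $y(t)=e+\sup_{s\le t}\|\theta(s)\|_{1,\alpha}$. By \eqref{eq:S1} and \eqref{eq:LP},
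\[
\|v\|_{2,\alpha}\le Cy,\qquad\|Q_j\nabla^2v\|_\infty\le C\min(1,2^{-\alpha j}y).
\]
Thus $\|\tilde u\|_{1,\alpha}\le Cy$ and $\|\nabla_3\tilde u\|_\infty\le C\log y$. Now \eqref{eq:transport} gives $y(t)\le y(0)+C\int_0^ty\log y\,ds$. So $y$ and $\|v\|_{2,\alpha}$ are bounded on $[0,\tau\wedge\xi)$, and \eqref{eq:blowup} excludes $\xi\le\tau$.
\end{proof}

\subsection{Estimates along trajectories}\label{sec:traj}

Until Section \ref{sec:end} we fix $N$ and modify the solution after time $\tau$. We set $u=0$ for $t\ge\tau$ and continue to transport $T$ by the flow of \eqref{eq:flow}. Thus
\[
T(t,x,z)=T\big(\tau,x-\gamma z(W_t-W_\tau),z\big),\qquad t\ge\tau.
\]
The horizontal gradient $\nabla T$ is continuous in $(t,x,z)$ and bounded by $N$ for all $t\ge0$.

A \emph{trajectory from time $s$} is a process $(X_t,Z_t)=\Phi_{s,t}(a)$, $t\ge s$, with $a$ measurable with respect to $\Fc_s$. Its restriction to $t\ge s'$ is a trajectory from time $s'$. Put
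\[
m(z)=\mu+\tfrac12\gamma^2z^2,\qquad\kappa(z,z')=K(z,z')/m(z).
\]
We extend $\kappa$ by zero for $z'\notin[0,1]$. It is then bounded and Lipschitz. With a trajectory we associate
\[
h_t=\int_s^t\nabla w(t',X_{t'},Z_{t'})\,dt',\qquad g_t=\int_s^t\int_0^1\kappa(Z_{t'},z')\nabla T(t',X_{t'},z')\,dz'\,dt'.
\]
Both are taken to be zero for $t\le s$. Let $h^j$ and $g^j$ be the same integrals with $Q_jw$ and $Q_jT$.

\begin{proposition}\label{prop:reduction}
For every trajectory from time $s$, every $p\ge2$, $\delta\le1$ and $j\ge0$,
\begin{gather}
\label{eq:hg}
\Big\|\sup_{t\le s+\delta}|h_t-g_{t\wedge\tau}|\Big\|_{p|s}\lesssim L\sqrt\delta,\\
\label{eq:hj}
\Big\|\sup_t|h^j_t|\Big\|_{p|s}\lesssim N^22^{-\beta j}.
\end{gather}
\end{proposition}

\begin{proof}
All computations take place before time $\tau$. Let $\psi_j=m^{-1}\nabla\Delta^{-1}Q_jw$. By \eqref{eq:w},
\[
\partial_t\psi_j+\tfrac12\gamma^2z^2\Delta\psi_j=\nabla Q_jw-m^{-1}\nabla Q_j\rho+m^{-1}\nabla\Delta^{-1}\div Q_j\Gc.
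\]
It\^o's formula along the trajectory gives
\[
d(h^j-g^j)=d\big[\psi_j(t,X,Z)\big]-\big(u\cdot\nabla_3\psi_j+m^{-1}\nabla\Delta^{-1}\div Q_j\Gc\big)dt-\gamma Z\,\nabla\psi_j\,dW.
\]
By \eqref{eq:blocks}, $|\psi_j|+|\partial_z\psi_j|\lesssim2^{-j}c_j$ and $|\nabla\psi_j|\lesssim c_j$. So the coefficient of $dt$ is $O(c_j+L2^{-j})$. If $4^j\delta\ge1$, the Burkholder--Davis--Gundy inequality yields
\begin{equation}\label{eq:hgj}
\Big\|\sup_{t\le s+\delta}|h^j_t-g^j_{t\wedge\tau}|\Big\|_{p|s}\lesssim(c_j+L2^{-j})\sqrt\delta,\qquad\delta\le t_*.
\end{equation}
If $4^j\delta<1$, then \eqref{eq:hgj} holds because both integrands are $O(2^jc_j)$. Summation over $j$ proves \eqref{eq:hg}.

In view of \eqref{eq:hgj}, to prove \eqref{eq:hj} it suffices to estimate $g^j_{t\wedge\tau}$. Let $S=\nabla Q_jT$ and $b(z,z')=\frac12\gamma^2(z-z')^2$. The function $S$ has finitely many horizontal Fourier modes. For fixed $z'$, It\^o's formula and \eqref{eq:T} give
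\begin{multline*}
d\big[S(t,X,z')\big]=\Big(b(Z,z')\Delta S+v(t,X,Z)\cdot\nabla S-\nabla Q_j(u\cdot\nabla_3T)\Big)dt\\
+\gamma(Z-z')\nabla S\,dW,
\end{multline*}
where the functions without arguments are evaluated at $(t,X,z')$. Let $\mathsf R_b=(2^j-b\Delta)^{-1}$ and
\[
H(t,x,z)=\int_0^1\kappa(z,z')\,\big(\mathsf R_{b(z,z')}S\big)(t,x,z')\,dz'.
\]
Since $b\Delta\mathsf R_b=2^j\mathsf R_b-I$, we obtain
\begin{multline*}
dg^j=-d\big[H(t,X,Z)\big]+\Big(2^jH+u\cdot\nabla_3H-\int_0^1\kappa\,\mathsf R_b\nabla Q_j(u\cdot\nabla_3T)\,dz'\Big)dt\\
+\gamma\Big(\int_0^1\kappa\,(Z-z')\,\mathsf R_b\nabla S\,dz'\Big)dW.
\end{multline*}
By \eqref{eq:LP}, the $L^\infty$ operator norm of $\mathsf R_b$ at frequency $2^j$ is $O((2^j+4^jb)^{-1})$. Its integral in $z'$ is $O(2^{-3j/2})$. The corresponding integral for $\partial_z\mathsf R_b=(\partial_zb)\Delta\mathsf R_b^2$ is $O(2^{-j})$. Moreover, $|S|\lesssim N$, $|u|\lesssim L$ and $|u\cdot\nabla_3T|\lesssim NL$. Hence $H$ and the coefficients of $dt$ and $dW$ are all $O(NL2^{-j/2})$. This proves \eqref{eq:hj}.
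\end{proof}

\subsection{The averaging estimate}\label{sec:avg}

The bound \eqref{eq:hj} is polynomial in $N$, and we need a logarithmic one. For $\lambda\ge L$ consider the statement
\begin{equation}\tag{$H_\lambda$}
\|h_{s+\delta}\|_{2|s}\le\lambda\sqrt\delta\quad\text{for all }s\ge0,\ \delta\le1/\lambda\text{ and all trajectories from time }s.
\end{equation}
It has a convenient normalization. Define
\begin{equation}\label{eq:scaling}
(v^\lambda,w^\lambda,T^\lambda)(t,x,z)=\big(\lambda^{-1/2}v,\lambda^{-1}w,T\big)\Big(\frac t\lambda,\frac x{\sqrt\lambda},z\Big),\qquad W^\lambda_t=\sqrt\lambda\,W_{t/\lambda},
\end{equation}
and rescale the filtration and $\tau$ accordingly. This preserves incompressibility, the form of \eqref{eq:flow} and the transport of $T$. The functionals $h$ and $g$ become
\[
h^\lambda_t=\lambda^{-1/2}h_{t/\lambda},\qquad g^\lambda_t=\lambda^{1/2}g_{t/\lambda}.
\]
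Assume $(H_\lambda)$. By Propositions \ref{prop:Lq} and \ref{prop:log}, the rescaled objects have the following properties.
\begin{enumerate}
\item[(a)] $|u|+|\nabla_3v|+|\partial_zw|+|T|\lesssim1$ and $|\nabla T|\le N$.
\item[(b)] The shear $\omega$, extended by zero for $z\notin[0,1]$, is bounded in $C^{1/4,1/2}$ for $t<\tau$. It vanishes for $t\ge\tau$.
\item[(c)] $\|h_{s+\delta}\|_{2|s}\le\sqrt\delta$ for $\delta\le1$ and all trajectories from time $s$.
\end{enumerate}
A tangent vector $(\eta_t,\zeta_t)=D\Phi_{s,t}(a)(\eta_s,\zeta_s)\in\Rb^2\times\Rb$ solves
\begin{equation}\label{eq:lin}
d\eta=\gamma\zeta\,dW+\big((\eta\cdot\nabla)v+\zeta\omega\big)dt,\qquad d\zeta=\eta\cdot dh+\zeta\,\partial_zw\,dt.
\end{equation}
By (a) and (c), Lemma \ref{lem:lin} in the Appendix applies to \eqref{eq:lin} in the rescaled variables.

\begin{proposition}\label{prop:avg}
Let $\lambda\ge L$ and assume $(H_\lambda)$. Then every trajectory from time $s_0$ satisfies
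\[
\|g_{s_0+\delta_0}\|_{2|s_0}\lesssim L\log L\,\sqrt{\delta_0},\qquad\delta_0\le1/\lambda.
\]
\end{proposition}

\begin{proof}
The asserted inequality is invariant under \eqref{eq:scaling}. So we use the rescaled variables, omit the superscript $\lambda$, and take $\delta_0\le1$.

\emph{Step 1: vertical scales.} Choose a smooth $\chi$, supported in $\{1/2\le|r|\le2\}$, with $\sum_\ell\chi(r/\ell)=1$ for $0<|r|\le1$. Here $\ell$ runs through $1,\frac12,\frac14,\dots$ For $b=(y,r)\in\Rb^2\times\Rb$ let
\[
k_t(r)=\chi(r)\kappa(Z_t,Z_t+\ell r),\qquad\Theta_t(y,r)=k_t(r)\,T(t,X_t+\ell y,Z_t+\ell r).
\]
Then $|\Theta_t|\lesssim1$, $|\nabla_y\Theta_t|\lesssim N\ell$, and
\[
g_{s_0+\delta_0}=\sum_\ell G_\ell,\qquad G_\ell=\int_{s_0}^{s_0+\delta_0}\int_\Rb\nabla_y\Theta_t(0,r)\,dr\,dt.
\]
The terms with $\ell<1/N$ sum to $O(\delta_0)$, and there are $O(L)$ other terms. It is therefore enough to fix $\ell$ and prove
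\begin{equation}\label{eq:shell}
\|G_\ell\|_{2|s_0}\lesssim\log L\,\sqrt{\delta_0}.
\end{equation}

\emph{Step 2: freezing the flow.} For $s_0\le s\le t$ let
\[
d_s(r)=\int_0^r\omega(s,X_s,Z_s+\ell r')\,dr',\qquad S_{s,t}(r)=\gamma r(W_t-W_s)+(t-s)d_s(r).
\]
We approximate the motion relative to the trajectory by $(y,r)\mapsto(y+S_{s,t}(r),r)$. For an interval $I=[s',s'+\delta']$ with $s'\ge s$, put
\[
A_s(I)=\int_I\int_\Rb\nabla_y\Theta_s\big(-S_{s,t}(r),r\big)\,dr\,dt.
\]
Condition on $\Fc_{s'}$ and fix $r$ in the support of $\chi$. The integrand has the form $(\gamma r)^{-1}\nabla\phi(t-s',W_t-W_{s'})$, with $\phi$ measurable with respect to $\Fc_{s'}$ and $|\phi|\lesssim1$. By \eqref{eq:Davie} and the bound on $\nabla_y\Theta_s$,
\begin{equation}\label{eq:germ}
\|A_s(I)\|_{2|s'}\lesssim\min\big(\sqrt{\delta'},N\delta'\big).
\end{equation}

Now let $I\subset[s,s+\delta]$ with $\delta\le1$, and let $E=\{s<\tau\le s+\delta\}$. Steps 3 and 4 show that
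\begin{equation}\label{eq:bias}
\Big\|\mathbf 1_{E^c}\,\Eb\big[A_{s'}(I)-A_s(I)\,\big|\,\Fc_{s'}\big]\Big\|_{2|s}\lesssim\delta^{7/6}.
\end{equation}
By \eqref{eq:germ} we may assume that $\delta$ is small.

\emph{Step 3: the relative motion.} For $b=(y,r)$ in the strip $\mathcal S_s=\{0\le Z_s+\ell r\le1\}$ define
\[
(Y_t,R_t)(b)=\ell^{-1}\Big[\Phi_{s,t}\big((X_s,Z_s)+\ell b\big)-(X_t,Z_t)\Big],\qquad Y^0_t(b)=y+S_{s,t}(r).
\]
The map $(Y_t,R_t):\mathcal S_s\to\mathcal S_t$ is a volume preserving bijection. It equals
\[
\int_0^1D\Phi_{s,t}\big((X_s,Z_s)+\vartheta\ell b\big)\,b\,d\vartheta.
\]
Let $B=\{b\in\mathcal S_s:|y|\le\delta^{2/5},\ |r|\le2\}$. For $b\in B$ and every $p$, Lemma \ref{lem:lin} gives
\begin{equation}\label{eq:YR}
\big\|\sup|Y_t|\big\|_{p|s}\lesssim\delta^{2/5},\qquad\big\|\sup|R_t-r|\big\|_{p|s}\lesssim\delta^{9/10}.
\end{equation}
In Steps 3 and 4 all suprema are over $t\in[s,s+\delta]$.

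By (a), the functions $d_t$ are uniformly Lipschitz. By (a) and (b), on $E^c$ and for $|r|\le2$,
\begin{equation}\label{eq:d}
|d_t(r)-d_s(r)|\lesssim\delta^{1/4}+\sup|W_t-W_s|^{1/2}.
\end{equation}
The drift of $Y$ is $\ell^{-1}[v(t,X+\ell Y,Z+\ell R)-v(t,X,Z)]=d_t(R)+O(|Y|)$. Hence
\[
d(Y-Y^0)=\gamma(R-r)\,dW+\big(d_t(r)-d_s(r)+O(|Y|+|R-r|)\big)dt.
\]
From \eqref{eq:YR} and \eqref{eq:d} we deduce
\[
\big\|\mathbf 1_{E^c}\sup|Y_t-Y^0_t|\big\|_{p|s}\lesssim\delta^{5/4}.
\]
Let $B'$ be the set of $b\in B$ for which $|Y_{s'}-Y^0_{s'}|>\delta^{6/5}$ or $|R_{s'}-r|>\delta^{4/5}$. Chebyshev's inequality with a large $p$, followed by integration in $b$, shows that its volume satisfies
\begin{equation}\label{eq:bad}
\big\|\mathbf 1_{E^c}|B'|\big\|_{2|s}\lesssim\delta^3.
\end{equation}

\emph{Step 4: proof of \eqref{eq:bias}.} Let $\mathsf p_\sigma$ be the centred Gaussian density on $\Rb^2$ with covariance $\sigma I$, and let
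\[
\Gamma^s_\sigma(y,r)=k_s(r)\,\nabla\mathsf p_{\gamma^2r^2\sigma}\big(y+\sigma d_s(r)\big),\qquad0<\sigma\le\delta.
\]
This function is $O(\sigma^{-1/2})$ in $L^1(\Rb^3)$ and $O(\sigma^{-3/2})$ in $L^\infty(\Rb^3)$. Write $T_s(b)=T(s,(X_s,Z_s)+\ell b)$. Integration by parts in $y$ gives
\[
\Eb[A_s(I)\mid\Fc_{s'}]=-\int_0^{\delta'}\int_{\mathcal S_s}T_s(b)\,U^0_\sigma(b)\,db\,d\sigma,\qquad U^0_\sigma=\Gamma^s_\sigma(Y^0_{s'},r).
\]
We apply this formula also with $s'$ in place of $s$, and then change variables by $(Y_{s'},R_{s'})$. Since $T$ is transported,
\[
\Eb[A_{s'}(I)\mid\Fc_{s'}]=-\int_0^{\delta'}\int_{\mathcal S_s}T_s(b)\,U_\sigma(b)\,db\,d\sigma,\qquad U_\sigma=\Gamma^{s'}_\sigma(Y_{s'},R_{s'}).
\]
No derivative of $T$ remains. It suffices to estimate $\int_0^\delta e_\sigma\,d\sigma$, where
\[
e_\sigma=\int_{\mathcal S_s}|U_\sigma-U^0_\sigma|\,db\lesssim\sigma^{-1/2}.
\]
By this trivial bound, the range $\sigma<\delta^{12/5}$ contributes $O(\delta^{6/5})$. The event $\{\sup|W_t-W_s|>\delta^{9/20}\}$ has conditional probability smaller than any power of $\delta$, so it is harmless too. We work on its complement, on $E^c$, and with $\delta^{12/5}\le\sigma\le\delta$.

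The $L^1(\mathcal S_s)$ norms of $U_\sigma$ and $U^0_\sigma$ equal the $L^1(\Rb^3)$ norms of $\Gamma^{s'}_\sigma$ and $\Gamma^s_\sigma$. This controls the mass of $U_\sigma$ outside $B$ and gives
\begin{equation}\label{eq:Scheffe}
e_\sigma\le2\int_B|U_\sigma-U^0_\sigma|\,db+2\int_{\mathcal S_s\setminus B}|U^0_\sigma|\,db+\|\Gamma^{s'}_\sigma-\Gamma^s_\sigma\|_{L^1}.
\end{equation}
We have $|k_{s'}(r')-k_s(r)|\lesssim|r'-r|+\delta$, and the right-hand side of \eqref{eq:d} is $O(\delta^{1/5})$. Differentiating the Gaussian, we find for $|y'-y|\le\sqrt\sigma$ that
\begin{equation}\label{eq:Gamma}
|\Gamma^{s'}_\sigma(y',r')-\Gamma^s_\sigma(y,r)|\lesssim\Big(\frac{|y'-y|}{\sqrt\sigma}+|r'-r|+\delta^{7/10}\Big)\sigma^{-3/2}e^{-c|y|^2/\sigma}.
\end{equation}
So the last term of \eqref{eq:Scheffe} is $O(\delta^{7/10}\sigma^{-1/2})$. The second term is $O(\delta\sigma^{-1/2})$, because $|Y^0_{s'}|\ge\frac12\delta^{2/5}$ wherever its integrand is non-zero. For the first term we use the $L^\infty$ bound on $B'$. On $B\setminus B'$ we use \eqref{eq:Gamma}, which applies because $\delta^{6/5}\le\sqrt\sigma$. Altogether
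\[
e_\sigma\lesssim\delta^{6/5}\sigma^{-1}+\delta^{7/10}\sigma^{-1/2}+|B'|\sigma^{-3/2},
\]
and therefore
\[
\int_0^\delta e_\sigma\,d\sigma\lesssim\delta^{6/5}\log(1/\delta)+\delta^{-6/5}|B'|.
\]
Together with \eqref{eq:bad} this proves \eqref{eq:bias}.

\emph{Step 5: summation over time scales.} Let $n_0=1$ and $n_{i+1}=n_i\lceil2n_i^{1/8}\rceil$, so that
\[
2n_i^{9/8}\le n_{i+1}\le3n_i^{9/8}.
\]
Divide $[s_0,s_0+\delta_0]$ into $n_i$ intervals of length $\delta_i=\delta_0/n_i$. Let $G^{(i)}$ be the sum of $A_{\min I}(I)$ over these intervals. Since $\nabla T$ is continuous, $G^{(i)}\to G_\ell$ almost surely. By \eqref{eq:germ}, $\|G^{(0)}\|_{2|s_0}\lesssim\sqrt{\delta_0}$.

The difference $G^{(i+1)}-G^{(i)}$ is a sum of $n_{i+1}$ terms $A_{s'}(I)-A_s(I)$. Here $I=[s',s'+\delta_{i+1}]$, and $[s,s+\delta_i]$ is the interval of level $i$ containing $I$. Subtract from each term its conditional expectation given $\Fc_{s'}$. This leaves orthogonal martingale differences. By \eqref{eq:germ}, their sum has $\|\cdot\|_{2|s_0}$ norm at most a multiple of
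\[
\sqrt{\delta_0}\,\min\big(1,Nn_{i+1}^{-1/2}\big).
\]
Consider next the conditional expectations. By \eqref{eq:bias}, their parts on the events $E^c$ contribute at most a multiple of
\[
n_{i+1}\delta_i^{7/6}\lesssim\sqrt{\delta_0}\,n_i^{-1/24}.
\]
The event $E$ occurs for at most one interval of level $i$. So by \eqref{eq:germ} the remaining parts contribute, pathwise, at most a multiple of
\[
\frac{n_{i+1}}{n_i}\sqrt{\delta_{i+1}}\lesssim\sqrt{\delta_0}\,n_i^{-7/16}.
\]
The last two bounds are summable in $i$. Since $\log n_i$ grows geometrically, only $O(\log L)$ indices satisfy $n_{i+1}\le N^2$. Hence $\sum_i\min(1,Nn_{i+1}^{-1/2})\lesssim\log L$. Fatou's lemma gives \eqref{eq:shell}.
\end{proof}

\begin{corollary}\label{cor:H}
There is a constant $C_*\ge1$, independent of $N$, such that $(H_\lambda)$ holds with $\lambda=C_*L\log L$.
\end{corollary}

\begin{proof}
Suppose that $(H_\lambda)$ holds for some $\lambda\ge L$. Proposition \ref{prop:avg}, Lemma \ref{lem:JN} applied to $g$, and \eqref{eq:hg} give
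\[
\|h_{s+\delta}\|_{2|s}\le C_1L\log L\,\sqrt\delta,\qquad\delta\le1/\lambda,
\]
with $C_1\ge1$ independent of $N$ and $\lambda$. Cutting the interval in half, we get the same bound with $2C_1$ for $\delta\le2/\lambda$. Put $\lambda_*=2C_1L\log L$. We have shown that $(H_\lambda)$ implies $(H_{\lambda/2})$ whenever $\lambda/2\ge\lambda_*$.

On the other hand, $|g_t|\lesssim N(t-s)$ and \eqref{eq:hg} show that $(H_{2^k\lambda_*})$ holds for large $k$. Downward induction on $k$ gives $(H_{\lambda_*})$.
\end{proof}

\subsection{Lipschitz estimates}

\begin{proposition}\label{prop:Lip}
There is $c_*>0$, independent of $N$, such that for all $s\ge0$
\[
\Pb\Big(\sup_{s\le t\le s+c_*/\log L}\big\|D(\Phi_{s,t}^{-1})\big\|_\infty\ge\sqrt N\Big)\lesssim N^{-1}.
\]
\end{proposition}

\begin{proof}
Fix $p>216/\beta$. In this proof $|\!|\!|Y|\!|\!|_q$ is the $L^q(\Omega)$ norm of $\sup|Y_t|$ over $s\le t\le s+c_*/\log L$. Let $J_t(a)=D\Phi_{s,t}(a)$.

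We apply Lemma \ref{lem:lin} in the variables \eqref{eq:scaling}, with $\lambda$ from Corollary \ref{cor:H}. Returning to the original variables, we get
\[
|\!|\!|J(a)|\!|\!|_{16p}\lesssim\sqrt\lambda\,e^{C\lambda c_*/\log L}=\sqrt\lambda\,N^{CC_*c_*}.
\]
Since $\det J=1$, we have $|J^{-1}|\lesssim|J|^2$. So we can choose $c_*\le1$ such that
\begin{equation}\label{eq:J}
|\!|\!|J(a)|\!|\!|_{8p}+|\!|\!|J(a)^{-1}|\!|\!|_{8p}\lesssim N^{1/8}\qquad\text{for all }a.
\end{equation}

To pass to the supremum in $a$ we need a modulus of continuity, and for this a polynomial loss in $N$ is acceptable. Let $|a-a'|\le1$. By \eqref{eq:J},
\[
|\!|\!|\Phi_{s,\cdot}(a)-\Phi_{s,\cdot}(a')|\!|\!|_{8p}\lesssim N^{1/8}|a-a'|.
\]
Let $\bar h=h(a')-h(a)$ be the difference of the functionals of the two trajectories. Since $|\nabla_3\nabla Q_jw|\lesssim4^j$, estimate \eqref{eq:hj} gives
\begin{equation}\label{eq:hbar}
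|\!|\!|\bar h|\!|\!|_{4p}\lesssim N^2\sum_{j\ge0}\min\big(2^{-\beta j},4^j|a-a'|\big)\lesssim N^2|a-a'|^{\beta/3}.
\end{equation}

The matrix $D\Sigma_t$ does not depend on the point, so it cancels in $M=J(a)^{-1}J(a')$. Thus $M_s=I$ and
\[
\frac{dM}{dt}=J(a)^{-1}\Big[Du\big(t,\Phi_{s,t}(a')\big)-Du\big(t,\Phi_{s,t}(a)\big)\Big]J(a').
\]
All entries of $Du$ other than $\nabla w$ have $C^{\beta/2}$ norm $O(N)$ by \eqref{eq:L}. Their contribution to $|\!|\!|M-I|\!|\!|_{2p}$ is $O(N^2|a-a'|^{\beta/2})$.

The contribution of $\nabla w$ to $M_t-I$ is
\[
\sum_{i=1}^2\int_s^tK_i\,d\bar h_i,\qquad K_i=J(a)^{-1}e_3\,e_i^{\mathsf T}J(a'),
\]
where $\bar h_1,\bar h_2$ are the components of $\bar h$. By \eqref{eq:lin}, the differentials of the first two rows of $J$ do not involve $\nabla w$. Neither does
\[
d(J^{-1}e_3)=-J^{-1}\big((\gamma\,dW,0)+\partial_zu\,dt\big).
\]
So $K_i$ is an It\^o process whose drift and diffusion coefficients are $O(L|J(a)^{-1}||J(a')|)$. We integrate by parts and use the Burkholder--Davis--Gundy inequality, \eqref{eq:J} and \eqref{eq:hbar}. This bounds the contribution of $\nabla w$ by a multiple of $LN^{9/4}|a-a'|^{\beta/3}$.

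Since $J(a)^{-1}-J(a')^{-1}=(M-I)J(a')^{-1}$, we conclude that
\[
|\!|\!|J(a)^{-1}-J(a')^{-1}|\!|\!|_p\lesssim\min\big(N^{1/8},N^3|a-a'|^{\beta/3}\big)\le N^{1/4}|a-a'|^{\beta/72}.
\]
We have $p\beta/72>3$, and $J$ is continuous and horizontally periodic in $a$. Kolmogorov's continuity theorem therefore gives $|\!|\!|\sup_a|J(a)^{-1}|\,|\!|\!|_p\lesssim N^{1/4}$. Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}\label{sec:end}

Let $N_n=\exp(2^n)$ and $\sigma_n=\tau_{N_n}$, for $n$ large. Then $N_{n+1}=N_n^2$ and $\log\log N_{n+1}\le n$. Put $\varepsilon_n=c_*/(2n)$ and
\[
B_n=\{\sigma_{n+1}<t_*,\ \sigma_{n+1}-\sigma_n\le\varepsilon_n\}.
\]
On $B_n$ there is a multiple $s\le t_*$ of $\varepsilon_n$ with $s\le\sigma_n\le\sigma_{n+1}\le s+2\varepsilon_n$. For this $s$,
\[
\|\nabla_3T(s)\|_\infty\le N_n,\qquad\|\nabla_3T(\sigma_{n+1})\|_\infty=N_n^2.
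\]
Since $T(t)=T(s)\circ\Phi_{s,t}^{-1}$, the derivative of $\Phi_{s,\sigma_{n+1}}^{-1}$ has supremum norm at least $N_n$. We apply Proposition \ref{prop:Lip} with $N=N_{n+1}$ to each of the $O(n)$ possible values of $s$. It follows that
\[
\Pb(B_n)\lesssim n\exp(-2^{n+1}).
\]

Choose an integer $k\ge2$ with $\frac12c_*\log k>t_*$. Then $\sum_{n=m}^{km-1}\varepsilon_n>t_*$ for every $m$. If $\sigma_{km}<t_*$, one of the events $B_m,\dots,B_{km-1}$ must therefore occur. Hence, for large $m$,
\begin{equation}\label{eq:final}
\Pb(\sigma_{km}<t_*)\lesssim\exp(-2^m).
\end{equation}
By Proposition \ref{prop:log}, $\sigma_{km}<\xi$ almost surely. Letting $m\to\infty$ we obtain $\Pb(\xi\le t_*)=0$. As $t_*$ is arbitrary, the solution is global.

Finally, for large $R$ choose $m$ with $N_{km}\le R<N_{k(m+1)}$. Then $2^m\ge\frac12(\log R)^{1/k}$, and \eqref{eq:final} gives \eqref{eq:tail} with $\vartheta=1/(2k)$. \qed

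\appendix

\section{The linearized flow}

The next lemma bounds solutions of \eqref{eq:lin} in terms of the increments of $h$. No bound on the derivative of $h$ is used.

\begin{lemma}\label{lem:lin}
Let $h$ be a continuous adapted $\Rb^2$-valued process of locally finite variation on $[s,\infty)$ such that
\[
\|h_{t'}-h_t\|_{2|t}\le\sqrt{t'-t},\qquad s\le t\le t'\le t+1.
\]
Let $b_1,b_2,b_3$ be progressively measurable and bounded by $C_0$. Let $(\eta,\zeta)$ solve
\[
d\eta=\gamma\zeta\,dW+(b_1\eta+b_2\zeta)\,dt,\qquad d\zeta=\eta\cdot dh+b_3\zeta\,dt,
\]
with $\Fc_s$-measurable initial values satisfying $|\eta_s|+|\zeta_s|\le3$. Then for $p\ge2$, $t\ge s$ and $\delta\le1$,
\begin{gather}
\label{eq:A1}
\Big\|\sup_{[s,t]}(|\eta|+|\zeta|)\Big\|_{p|s}\le Ce^{C(t-s)},\\
\label{eq:A2}
\Big\|\sup_{[s,s+\delta]}|\eta-\eta_s|\Big\|_{p|s}\le C\sqrt\delta,\qquad\Big\|\sup_{[s,s+\delta]}|\zeta-\zeta_s|\Big\|_{p|s}\le C\big(\sqrt\delta\,|\eta_s|+\delta\big).
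\end{gather}
The constant $C$ depends only on $p$, $\gamma$ and $C_0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:JN}, for every finite stopping time $\sigma\ge s$,
\begin{equation}\label{eq:hsup}
\Big\|\sup_{[\sigma,\sigma+\delta]}|h-h_\sigma|\Big\|_{p|\sigma}\le C_p\sqrt\delta.
\end{equation}
Let $\sigma_0=s$ and
\[
\sigma_{i+1}=(\sigma_i+1)\wedge\inf\{t\ge\sigma_i:|h_t-h_{\sigma_i}|\ge1\}.
\]
By continuity, $\sigma_i\to\infty$. On $[\sigma_i,\sigma_{i+1}]$ put $\hat\zeta=\zeta-(h-h_{\sigma_i})\cdot\eta$. Then
\begin{equation}\label{eq:gauge}
d\hat\zeta=-(h-h_{\sigma_i})\cdot d\eta+b_3\zeta\,dt.
\end{equation}
So $(\eta,\hat\zeta)$ solves a linear It\^o equation with bounded coefficients. Let $G_i$ be the supremum, over this interval, of the norm of the solution operator for $(\eta,\zeta)$ started at $\sigma_i$. The standard moment estimate gives $\|G_i\|_{2p|\sigma_i}\le C$.

By \eqref{eq:hsup}, $\Pb(\sigma_{i+1}-\sigma_i<\delta\mid\Fc_{\sigma_i})\le C\delta$. By the Cauchy--Schwarz inequality we can therefore choose $\Lambda=\Lambda(p,\gamma,C_0)$ so large that
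\[
\Eb\big[G_i^pe^{-\Lambda(\sigma_{i+1}-\sigma_i)}\,\big|\,\Fc_{\sigma_i}\big]\le\tfrac12.
\]
Now
\[
\sup_{t\ge s}e^{-\Lambda(t-s)}\big(|\eta_t|+|\zeta_t|\big)^p\le Ce^\Lambda\sum_{i\ge0}\prod_{k\le i}G_k^pe^{-\Lambda(\sigma_{k+1}-\sigma_k)},
\]
and the sum has conditional expectation at most $1$. This proves \eqref{eq:A1}.

The first bound in \eqref{eq:A2} follows from \eqref{eq:A1} and the equation for $\eta$. For the second, we integrate by parts as in \eqref{eq:gauge}:
\[
\zeta_t-\zeta_s=(h_t-h_s)\cdot\eta_t-\int_s^t(h-h_s)\cdot d\eta+\int_s^tb_3\zeta\,dt'.
\]
By \eqref{eq:hsup} and the bound on $\eta$, the first term is $O(\sqrt\delta\,(|\eta_s|+\sqrt\delta))$ in the required norm. By \eqref{eq:hsup}, \eqref{eq:A1} and the Burkholder--Davis--Gundy inequality, the other two are $O(\delta)$.
\end{proof}

\end{document}
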